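\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\trdeg}{trdeg}

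\title[Polynomial bounds for Schmidt's theorem]{Polynomial bounds for Schmidt's theorem and the structure of rational points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 1985, Schmidt showed that $s$ rational forms of odd degree in $n$ variables always have $\gg P^{n-v}$ common integer zeros of height at most $P$, where $v$ is independent of $n$ but grows extremely fast with $s$. We show that, for each fixed degree, $v$ is at most polynomial in $s$. This follows from a structure theorem valid in all degrees and over every number field. A variety of codimension $c$, cut out by forms of bounded degree, is birationally fibred over a base of dimension polynomial in $c$, and the fibres satisfy the Hasse principle, weak approximation and the Hardy--Littlewood formula. The main tool is a relative version of the circle method, in which the rank required of a form does not depend on the number of equations of lower degree.
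\end{abstract}

\maketitle

\section{Introduction}

Fix a number field $K$ of degree $\kappa$, and let $Z\subset\A^n$ be the common zero locus of $s$ forms over $K$ of degrees at most $d$. Write $N_Z(P)$ for the number of points of $Z$ whose coordinates are integers of $K$ with all conjugates bounded by $P$. For odd degrees, Birch \cite{Birch-odd} showed that $Z(K)\ne\{0\}$ once $n$ is large in terms of $d,s,K$. Schmidt \cite{Schmidt} later proved the much stronger estimate $N_Z(P)\gg P^{n-v(d,s)}$ for $K=\Q$. Both proofs give bounds of recursive type.

Much more is now known about Birch's theorem. Dietmann and Wooley \cite{DW} show that $n>30s^2$ suffices for rational cubic forms. For every $d$, Lampert, Snowden and Ziegler \cite{LSZ} bound the codimension of the Zariski closure $\overline{Z(K)}$ by a polynomial in $s$. Their argument does not count points, and they remark on the weak dependence on $s$ in Schmidt's theorem. Our first result makes that dependence polynomial.

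\begin{theorem}\label{thm:schmidt}
For every $d$ there are $A=A(d)$ and $B=B(d)$ such that, if the degrees are odd or $K$ is totally imaginary, then
\[
N_Z(P)\gg P^{\kappa(n-A(s+\kappa)^B)}.
\]
\end{theorem}

Implied constants may depend on $Z$ and $K$. The parity of the degrees matters only for the existence of points. For \emph{arbitrary} equations, a large Zariski closure forces a large count.

\begin{theorem}\label{thm:gap}
For every $d$ there are $A=A(d)$ and $B=B(d)$ with the following property. Let $Z$ be cut out by any number of forms of degree at most $d$, and put $c=\codim_{\A^n}\overline{Z(K)}$. Then
\[
P^{\kappa(n-A(c+\kappa)^B)}\ll N_Z(P)\ll P^{\kappa(n-c)}.
\]
\end{theorem}

Both theorems come from a description of the rational points themselves. The following terminology is adapted from \cite{BR}.

\begin{definition}\label{def:HL}
Let $X\subset\A^n$ be defined by forms $g_1,\dots,g_r$ over $\Q$ whose degrees sum to $D$. Let $X^{\rm ns}\subset X$ be the locus where their Jacobian has rank $r$. We call $X$ a \emph{Hardy--Littlewood variety} if the following holds whenever $X^{\rm ns}(\Q_v)\neq\emptyset$ for all places $v$. There are Radon measures $\mu_\infty$ on $X(\R)$ and $\mu_p$ on $X(\Z_p)$, equal on $X^{\rm ns}$ to the Leray measures $|dx/dg|_v$, such that $\prod_p\mu_p(X(\Z_p))$ converges absolutely to a positive number and
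\[
\lim_{P\to\infty}P^{D-n}\sum_{x\in X(\Z)}w(x/P)\chi(x)=\int w\,d\mu_\infty\cdot\int\chi\,d\Big(\prod_p\mu_p\Big)
\]
for all $w\in C_c^\infty(\R^n)$ and all periodic functions $\chi$ on $\Z^n$. Over $K$, we apply this definition to the system obtained by expanding in an integral basis.
\end{definition}

By choosing $w$ and $\chi$ with small support, we see that the projectivization $\PP(X^{\rm ns})$ satisfies the Hasse principle and weak approximation. If it has a rational point, then $N_X(P)\asymp P^{\kappa(n-D)}$. Here is our main result.

\begin{theorem}\label{thm:structure}
For every $d$ there are $A=A(d)$ and $B=B(d)$ with the following property. Let $Z$ be as in theorem \ref{thm:gap}, and let $Y\subset\PP(Z)$ be an irreducible closed $K$-subvariety of codimension $c$ in $\PP^{n-1}$. Put $R=A(c+\kappa)^B$.

Then there are a dense open $Y^\circ\subset Y$, a morphism $\pi:Y^\circ\to W$ with $\dim W\le R$, and an algebraic family $(X_w)_{w\in W}$ of geometrically irreducible complete intersections $X_w\subset Z$, each defined by at most $R$ forms of degree at most $d$, such that:
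\begin{enumerate}
\item every $y\in Y^\circ$ lies in $\PP(X_{\pi(y)}^{\rm ns})$;
\item $X_w$ is a Hardy--Littlewood variety for every $w\in W(K)$;
\item if $Y$ is a component of $\PP(Z)$, then each fibre $\pi^{-1}(w)$ is open in $\PP(X_w)$.
\end{enumerate}
\end{theorem}

In case (3), a point of $W(K)$ lifts to $Y^\circ(K)$ as soon as it lifts over every completion. So, however large $n$ is and however singular $Z$ is, the global difficulty of finding points on $Y^\circ$ is confined to a variety of polynomially bounded dimension. Some base is unavoidable, since $Z$ may be a cone over an arbitrary variety. The idea of fibring by the values of forms of high strength is not new (see \cite{CM,AH}), but the usual regularization gives a base whose dimension is of recursive type.

We deduce theorem \ref{thm:structure} from a variant of the relative regularization of \cite{LZ,LSZ} and the following analytic result. Suppose a system contains $s_e$ forms of degree $e$. Its \emph{relative Birch rank} $t_e$, defined in the next section, measures how nonsingular these forms are on the variety cut out by the forms of lower degree.

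\begin{theorem}\label{thm:circle}
For every $d$ there is $C=C(d)$ such that a system of rational forms of maximal degree $d$ which satisfies
\[
t_e\ge C\,(s_e+s_{e+1}+\dots+s_d)\qquad(1\le e\le d)
\]
defines a Hardy--Littlewood variety.
\end{theorem}

The closest earlier results are those of Birch \cite{Birch}, Schmidt \cite{Schmidt}, Browning and Heath-Brown \cite{BHB}, and Frei and Madritsch \cite{FM}. In all of them, the forms of top degree need rank larger than the \emph{total} number of equations. Regularization creates many equations of lower degree, so this requirement keeps growing during the process. That is the source of the weak bound in Schmidt's theorem. In theorem \ref{thm:circle}, the numbers $s_1,\dots,s_{e-1}$ do not appear in the bound required of $t_e$. The condition is also linear, as in the work of Rydin Myerson \cite{RM1,RM2} on systems of a single degree.

Several ideas in the proof have known sources. Proposition \ref{prop:H} is a form of Rydin Myerson's repulsion principle, applied at finite places. (According to \cite{Yeon}, he has also used a $p$-adic repulsion for systems of differing degrees.) Lemma \ref{lem:three} contains relative analogues of Davenport's shrinking lemma \cite{Dav} and of Lovett's subadditivity of analytic rank \cite{Lovett}. The use of a pseudorandom majorant follows Green and Tao \cite{GT}. Over finite fields, equidistribution under a relative rank hypothesis is due to Lampert and Ziegler \cite{LZ}.

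The exponents $B$ are inherited from the algebraic results of \cite{Lampert,LSZ}, and we do not make them explicit. In particular, we do not reduce the number of variables needed for a single zero, and we do not decide whether $B=1$ is admissible.

Section 2 derives the first three theorems from theorem \ref{thm:circle}. Sections 3 and 4 treat multi-linear exponential sums, section 5 proves a Weyl inequality on a variety, and section 6 completes the proof.

\section{Deduction of theorems \ref{thm:schmidt}, \ref{thm:gap} and \ref{thm:structure}}

All fields in this section have characteristic zero. We take theorem \ref{thm:circle} for granted, with $C(d)$ increasing in $d$.

\begin{definition}
A \emph{tower} over $k$ is a sequence $\cF=(\cF_1,\dots,\cF_d)$, where the \emph{layer} $\cF_e$ consists of $s_e\ge0$ forms of degree $e$ over $k$. Put $S_e=s_e+\dots+s_d$.

The \emph{strength} of a form $f$ modulo a homogeneous ideal $I$ is the least $r\geq 0$ such that $f\equiv g_1h_1+\dots+g_rh_r \pmod I$, with $g_a,h_a$ forms of positive degrees summing to $\deg f$. It is infinite if there is no such $r$.

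The tower is \emph{$(A,B,r)$-strong} if, for each $e$, every nontrivial linear combination of $\cF_e$ has strength greater than $A(S_e+r)^B$ modulo $(\cF_{<e})$. It is \emph{absolutely} $(A,B,r)$-strong if this holds over $\overline k$.
\end{definition}

Write $f_e$ for the vector of forms in $\cF_e$, and $F_e$ for the symmetric $e$-linear map with $F_e(x,\dots,x)=e!f_e(x)$. Given vectors $h_i$ and a set $J$ of indices, we abbreviate $F_{|J|}((h_i)_{i\in J})$ to $F(h_J)$.

\begin{definition}
Let $Y_e\subset(\A^n)^{e-1}$ be defined by the equations $F(h_J)=0$ for $\emptyset\ne J\subset[e-1]$. There are $r_e=\sum_j\binom{e-1}{j}s_j$ scalar equations. Let $\Sigma_e\subset Y_e$ be the locus where the components of the maps
\[
v\mapsto F_{|J|+1}(h_J,v)\qquad(J\subset[e-1])
\]
form a linearly dependent family of linear forms. The \emph{relative Birch rank} in degree $e$ is
\[
t_e=n(e-1)-r_e-\dim\Sigma_e,
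\]
with $t_e=\infty$ if $\Sigma_e$ is empty.
\end{definition}

The fibre of $Y_{e+1}\to Y_e$ over a point of $\Sigma_e$ lies in $\Sigma_{e+1}$ and is cut out by $r_{e+1}-r_e$ homogeneous linear equations. Hence $t_e\ge t_{e+1}$.

We use the following results from the literature.

\begin{theorem}\label{thm:quoted}
Fix $d$. There are $A_0,B_0$ such that the following hold for all $r\ge1$.
\begin{enumerate}
\item \cite[Theorem 1.5]{LSZ} Given $A,B$, there are $A',B'$, depending only on $d,A,B$, such that every $(A',B',r)$-strong tower over a field of characteristic zero is absolutely $(A,B,r)$-strong.
\item \cite[Corollary 3.4]{Lampert}, \cite[Lemmas 3.4 and 3.5]{LSZ} An absolutely $(A_0,B_0,r)$-strong tower defines a geometrically integral complete intersection. Its Jacobian has full rank on this variety outside a subset of codimension greater than $r$.
\item \cite[Theorem 3.5]{Lampert} Let $\cT=(\cT_1,\dots,\cT_e)$, with $e\le d$, be an absolutely $(A_0,B_0,r)$-strong tower of forms which are bi-homogeneous in $(x,y)$. Suppose that $\cT_e$ is nonempty and that its forms have a common bi-degree, positive in $y$. Then the $y$-gradients of the forms of $\cT$ which involve $y$ are independent on $Z(\cT_{<e})$ outside a subset of codimension greater than $r$.
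\item \cite[Theorems 1.1 and 1.3]{LSZ} Under the hypotheses of theorem \ref{thm:schmidt}, we have $\codim_{\A^n}\overline{Z(K)}\le A_0s^{B_0}$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:strongHL}
There are $A_1,B_1$, depending only on $d$, such that every absolutely $(A_1,B_1,\kappa)$-strong tower over $K$ defines a Hardy--Littlewood variety.
\end{lemma}

\begin{proof}
Expand the tower in an integral basis. Over $\overline\Q$, after linear changes of the variables and of the forms, the result is the union of the $\kappa$ conjugate towers in disjoint sets of variables. Setting all but one of these sets of variables to zero shows that the absolute relative strength of each layer has not decreased. Since $\kappa S_e+1\le(S_e+\kappa)^2$, it suffices to treat a tower over $\Q$ which is absolutely $(A,B_0,1)$-strong, where $A=A_0(2^d+C)^{B_0}$.

We may assume $s_d\ge1$, and must show that $t_e\ge CS_e$. The linear forms are independent, so $t_1=\infty$. Since $t_e\ge t_{e+1}$, we need only consider $e\ge2$ with $s_e\ge1$.

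Let $\cT$ be the tower on $(\A^n)^e$ whose $j$-th layer consists of the components of $F(h_J)$ for $J\subset[e]$ with $|J|=j$. Given a nontrivial combination of this layer, choose a set $J$ which occurs in it. Substitute $h_i=x$ for $i\in J$ and $h_i=0$ otherwise. This gives a nontrivial combination of $\cF_j$ and maps $(\cT_{<j})$ into $(\cF_{<j})$. As $|\cT_j|\le2^ds_j$, it follows that $\cT$ is absolutely $(A_0,B_0,CS_e)$-strong.

Let $\rho$ be the number of forms in $\cT_{<e}$ which involve $h_e$. By theorem \ref{thm:quoted}(2), $\dim Z(\cT_{<e})=ne-r_e-\rho$. The preimage of $\Sigma_e$ in this variety has dimension at least $\dim\Sigma_e+n-\rho$. By theorem \ref{thm:quoted}(3) with $y=h_e$, its codimension exceeds $CS_e$. Thus $t_e>CS_e$.
\end{proof}

The regularization in \cite{LZ,LSZ} sets the factors of a form of low strength equal to zero. We instead fix their values at a given point, and keep track of the field which these values generate.

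\begin{proposition}\label{prop:reg}
Given $A,B,d$, there are $E,E'$ with the following property. Let $K\subset L$ be fields, let $\xi\in L^n$ have $\xi_1=1$, and let $I$ be generated by at most $r$ forms of degree $d$ over $K$ which vanish at $\xi$. Then there are a finitely generated extension $k$ of $K$ inside $L$ and an $(A,B,r)$-strong tower $\cF$ over $k$, with at most $Er^{E'}$ forms, such that:
\begin{enumerate}
\item $\cF$ vanishes at $\xi$, and $I\subset(\cF)$;
\item if $\zeta$ is a zero of $\cF$ over an extension of $k$, and $\zeta_1=1$, then $k\subset K(\zeta)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Define
\[
n_d=r,\qquad \tau_e=A(n_e+r)^B,\qquad n_{e-1}=n_e+2n_e\tau_e.
\]
Start with $k=K$ and the given generators. Suppose that some nontrivial $k$-linear combination $f$ of $\cF_e$ satisfies
\[
f\equiv\sum_{a\le\tau_e}g_ah_a\pmod{(\cF_{<e})}
\]
over $k$. Adjoin all the values $g_a(\xi),h_a(\xi)$ to $k$. Delete one form which occurs in $f$, and add the forms
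\begin{equation}\label{eq:new}
g_a-g_a(\xi)x_1^{\deg g_a},\qquad h_a-h_a(\xi)x_1^{\deg h_a}
\end{equation}
to the layers of their degrees. The new forms vanish at $\xi$. Since $\sum_a g_a(\xi)h_a(\xi)=0$, the deleted form lies in the new ideal. Thus the ideals increase.

By downward induction on $e$, at most $n_e$ forms of degree at least $e$ ever appear. Indeed, each of them is deleted at most once and then contributes at most $2\tau_e$ new forms. The process therefore stops after at most $n_1$ steps. The final tower is $(A,B,r)$-strong and has at most $n_1$ forms, and $n_1$ is bounded by a polynomial in $r$.

For (2), note that $\zeta$ is a zero of all the forms \eqref{eq:new}. If the field before a given step lies in $K(\zeta)$, then so do $g_a(\xi)=g_a(\zeta)$ and $h_a(\xi)=h_a(\zeta)$. Induction on the steps gives $k\subset K(\zeta)$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:structure}]
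After multiplying by monomials, we may assume that all the equations of $Z$ have degree $d$. Choose $g_1,\dots,g_c$ in their $K$-span so that $g_i$ vanishes on no component of $Z(g_1,\dots,g_{i-1})$ which is not contained in $Z$. Then $Z(g_1,\dots,g_c)=Z\cup Z'$, where each component of $Z'$ has codimension $c$ and is not contained in $Z$. In particular, $Y\not\subset\PP(Z')$.

After permuting the coordinates, the generic point of $Y$ is a vector $\xi\in K(Y)^n$ with $\xi_1=1$. Apply proposition \ref{prop:reg} to $(g_1,\dots,g_c)$ with $r=c+\kappa$. By theorem \ref{thm:quoted}(1), we can choose the constants so that $\cF$ is both absolutely $(A_0,B_0,r)$-strong and absolutely $(A_1,B_1,r)$-strong. Then $X=Z(\cF)$ is geometrically irreducible. It lies in $Z\cup Z'$ and contains $\xi\notin Z'$, so $X\subset Z$.

Let $\zeta$ be the generic point of $\PP(X)$, with $\zeta_1=1$. Since $k\subset K(\zeta)$,
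\begin{equation}\label{eq:trdeg}
\trdeg_Kk+\dim\PP(X)=\trdeg_KK(\zeta)\le n-1.
\end{equation}
It follows that $\trdeg_Kk\le|\cF|$, and that
\[
\trdeg_kk(\xi)=n-1-c-\trdeg_Kk\ge\dim\PP(X)-c.
\]
So $\xi$ has codimension at most $c$ in $\PP(X)$. By theorem \ref{thm:quoted}(2), it lies in $X^{\rm ns}$.

Let $W$ be a $K$-variety with function field $k$, and let $\pi$ be the rational map given by $k\subset K(Y)$. Shrink $W$ so that the coefficients of $\cF$ are regular on it, and put $X_w=Z(\cF_w)$. The set of $w$ for which $X_w\subset Z$ and $\cF_w$ has both strength properties is constructible, and it contains the generic point. We may therefore assume that it is all of $W$. Lemma \ref{lem:strongHL} now gives (2). Since $\xi\in X^{\rm ns}$, statement (1) holds on a dense open $Y^\circ$.

Finally, suppose that $Y$ is a component of $\PP(Z)$. Then $\xi$ lies on no other component, so $\PP(X)\subset Y_k$, and we may replace $n-1$ by $\dim Y$ in \eqref{eq:trdeg}. This shows that $\xi$ is the generic point of $\PP(X)$. Thus $y\mapsto(\pi(y),y)$ is a birational map from $Y$ to the total space of the family $\PP(X_w)$. After shrinking $Y^\circ$ it is an open immersion, which gives (3).
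\end{proof}

\begin{proof}[Proof of theorems \ref{thm:schmidt} and \ref{thm:gap}]
A variety of dimension $n-c$ meets a grid $S^n$ in $O(|S|^{n-c})$ points. This gives the upper bound in theorem \ref{thm:gap}.

The lower bound is trivial if $Z(K)=\{0\}$. Otherwise, let $Y$ be a component of $\PP(\overline{Z(K)})$ of codimension $c$. Its $K$-points are dense, so there is $y\in Y^\circ(K)$. Then $X_{\pi(y)}\subset Z$ is a Hardy--Littlewood variety with a nonsingular $K$-point, and its degrees sum to at most $dR$. Hence $N_Z(P)\gg P^{\kappa(n-dR)}$. This proves theorem \ref{thm:gap}, and theorem \ref{thm:schmidt} follows by theorem \ref{thm:quoted}(4).
\end{proof}

\section{Preliminaries}

The rest of the paper proves theorem \ref{thm:circle}, and makes no use of theorem \ref{thm:quoted}. The hypothesis on $t_1$ says that the linear forms are independent. Restricting to their kernel leaves the $t_e$ unchanged, and changes the Leray measures by constants whose product is $1$. Clearing denominators has the same effect. So we fix a tower with integer coefficients such that
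\[
s_1=0,\qquad s_d\ge1,\qquad t_e\ge\Lambda S_e\quad(1\le e\le d).
\]

Each statement below involves some number $m$ of vector variables, and is asserted for $\Lambda$ sufficiently large in terms of $d$ and $m$. The letters $\eta$ and $M$ denote positive constants which depend only on $d,m$ and may change from line to line. Our inductions are on the degree, so the values of $m$ eventually used are bounded in terms of $d$.

Implied constants may depend on the tower, on $\Lambda$ and $m$, on the weight function, and on an exponent $N$ when one appears. They never depend on boxes, moduli, phases or prescribed values. We write $\psi(t)=\exp(2\pi it)$.

\subsection{Positivity}

A \emph{box} is a tuple $\bP=(P_1,\dots,P_m)$ of real numbers $P_i\ge1$. For $J\subset[m]$ put
\[
|\bP|=\prod_iP_i,\qquad \bP_J=(P_i)_{i\in J},\qquad V_J=|\bP_J|^{s_{|J|}}.
\]
Thus $F(h_J)$ takes $O(V_J)$ values when $|h_i|\ll P_i$. We write $\E_\bP$, or just $\E$, for $|\bP|^{-n}\sum_{h\in(\Z^n)^m}$. A \emph{weight} is a real function $w\in C_c^\infty(\R^{nm})$. Inside $\E_\bP$, it is always evaluated at $(h_1/P_1,\dots,h_m/P_m)$.

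Fix an even function $\gamma\in C_c^\infty(\R^n)$ with $\gamma\ge0$, $\hat\gamma\ge0$ and $\int\gamma=1$. In particular $\gamma(0)>0$. We also write $\gamma$ for the weight $\prod_i\gamma(h_i)$. Poisson summation gives
\begin{equation}\label{eq:poisson}
P^{-n}\sum_{v\in\Z^n}\gamma(v/P-z)\psi(\xi\cdot v)=\sum_{k\in\Z^n}\hat\gamma(P(k-\xi))\,\psi(Pz\cdot(\xi-k)).
\end{equation}
For a subgroup $L\subset\Z^n$, the indicator of $u+L$ is the average of $\psi(\omega\cdot(v-u))$ over the annihilator of $L$. Since $\hat\gamma\ge0$, we deduce that
\begin{equation}\label{eq:coset}
\Big|\sum_{v\in u+L}\gamma(v/P-z)\psi(\xi\cdot v)\Big|\le\sum_{v\in L}\gamma(v/P)\psi(\xi\cdot v).
\end{equation}

\begin{lemma}\label{lem:pos}
Let $I\subset[m]$ with $|I|\ge2$. Let $\phi=\sum_J\phi_J(h_J)$ be a sum of real multi-linear forms, with $\phi_J=0$ for $J\supsetneq I$. For $J$ in some family of subsets, let $y_J+\Gamma_J$ be a coset of a subgroup of $\Z^{s_{|J|}}$. Put $y_J'=0$ if $J$ meets $I$, and $y_J'=y_J$ otherwise. Then
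\[
\Big|\E\,w\,\psi(\phi)\prod_J\one[F(h_J)\in y_J+\Gamma_J]\Big|\ll\sum_{\gamma'}\E\,\gamma'\,\psi(\phi_I)\prod_J\one[F(h_J)\in y'_J+\Gamma_J].
\]
Here $\gamma'$ runs over finitely many translates of $\gamma$, translated only in the variables outside $I$, and each term on the right is nonnegative. The translates and the constant depend only on bounds for the support and the derivatives of $w$.
\end{lemma}

\begin{proof}
A partition of unity writes $w$ as a finite sum of translates of $\gamma$, each multiplied by a smooth function of compact support. By Fourier inversion, these functions can be absorbed into the linear terms of $\phi$. So we may assume that $w$ is a translate of $\gamma$.

Take $i\in I$ and fix the other variables. The conditions with $i\in J$ confine $h_i$ to a coset or to the empty set. Apply the triangle inequality and \eqref{eq:coset}. This centres the weight of $h_i$, replaces $y_J$ by $0$ for $J\ni i$, and removes every $\phi_J$ with $i\notin J$. The resulting sum is nonnegative. After we have done this for each $i\in I$, the only phase left is $\phi_I$.
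\end{proof}

For a box $\bP$ of length $e\ge2$ and $\alpha\in(\R/\Z)^{s_e}$, define the \emph{relative bias}
\[
\cB_\bP(\alpha)=\E_\bP\,\gamma\,\psi(\alpha\cdot F_e(h))\prod_{2\le|J|<e}V_J\one[F(h_J)=0].
\]
By \eqref{eq:coset}, the inner sum over any one variable is nonnegative. Keeping only the terms with $h_1=\dots=h_{e-1}=0$, we find that
\begin{equation}\label{eq:lower}
|\bP|^{-n}\ll\cB_\bP(\alpha)=\cB_\bP(-\alpha)\le\cB_\bP(0).
\end{equation}

We will often relax equations to congruences by means of the identity
\begin{equation}\label{eq:relax}
\one[u=y]=\one[u\equiv y\bmod Q]\int_{(\R/\Z)^s}\psi(\mu\cdot(u-y))\,d\mu\qquad(u,y\in\Z^s).
\end{equation}
Given positive integers $Q_J\le|\bP_J|$ and vectors $y_J$, put
\begin{equation}\label{eq:nu}
\nu(h)=\prod_{2\le|J|<e}Q_J^{s_{|J|}}\one[F(h_J)\equiv y_J\bmod Q_J].
\end{equation}
If $m=e$ and all $y_J=0$, then
\begin{equation}\label{eq:compare}
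\cB_\bP(\alpha)\prod_J\frac{Q_J^{s_{|J|}}}{V_J}\ll\E_\bP\,\gamma\,\nu\,\psi(\alpha\cdot F_e(h))\ll\cB_\bP(\alpha).
\end{equation}
The first inequality follows from \eqref{eq:relax} and lemma \ref{lem:pos}. For the second, split the sum according to the $O(\prod_JV_J/Q_J^{s_{|J|}})$ possible values of $(F(h_J))_J$, and apply lemma \ref{lem:pos} to each part.

\subsection{Integrating out variables}

Call a function $\nu\ge0$ \emph{$\delta$-uniform} if $\E\,w\nu=\int w+O_w(\delta)$ for every weight $w$.

\begin{lemma}\label{lem:marginal}
Split the variables into two groups $u,z$. Suppose that $\nu(u,z)$ vanishes wherever $\nu_0(u)$ does. Suppose also that $\nu_0(u)$, $\nu(u,z)$ and $\nu(u,z)\nu(u,z')/\nu_0(u)$ are $\delta$-uniform, where $\delta\ll1$ and $0/0=0$. Then, with $\bar w=\int w\,dz$,
\[
\E_u\big|\E_z\,w\nu-\bar w\nu_0\big|\ll\delta^{1/2}.
\]
\end{lemma}

\begin{proof}
The mass of $\nu_0$ on the relevant range of $u$ is $O(1)$. By Cauchy--Schwarz, the square of the left side is $\ll\E_u\,\nu_0^{-1}(\E_z\,w\nu-\bar w\nu_0)^2$. Expanding the square gives $(1-2+1)\int\bar w^2+O(\delta)$.
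\end{proof}

\subsection{Chains of boxes}

Our moduli will be products of primes of many different sizes. Put $\theta=2^{-d-3}$.

\begin{definition}
A box is \emph{$e$-balanced} if $\max P_i\le(\min P_i)^{2^{d-e+1}}$. A prime $\ell>d$ is \emph{suitable} for the box if
\[
(\max P_i)^\theta\le\ell\le(\min P_i)^{1/4}.
\]
Let $\bP$ be $e$-balanced of length $e$. A \emph{chain} from $\bP$ is a sequence $\bP=\bP^{(0)},\dots,\bP^{(k)}$ of $e$-balanced boxes, with $k\ge0$, in which each step divides one side of the current box by a prime suitable for that box. Write $U_i=|\bP^{(i)}|$. The \emph{modulus} of the chain is the integer $U_0/U_k$.

For $T\ge1$, an integer $Q$ has \emph{level $T$} for $\bP$ if $Q=1$, or if $Q$ is the modulus of a chain from $\bP$ with $U_k\ge T^{1/S_e}$.
\end{definition}

In any chain we have $U_i^{3/4}\le U_{i+1}\le U_i/2$.

\begin{lemma}\label{lem:chain}
For $\bP$ as above and $T\ge1$, there is a chain with $U_k\ll T^{2/S_e}$, such that either $k=0$ or $U_k\ge T^{1/S_e}$. Its modulus $Q$ has level $T$ and satisfies $(|\bP|/Q)^{s_e}\ll T^2$.
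\end{lemma}

\begin{proof}
Since $(\max P_i)^\theta\le(\min P_i)^{1/8}$, a suitable prime $\ell$ exists once $|\bP|$ exceeds some $N_0=N_0(d)$. Divide the largest side by $\ell$. Either the smallest side is unchanged, or the new box satisfies $\max\le\min^{4/3}$. In both cases the new box is $e$-balanced. Continue as long as $U_i>\max(N_0,T^{2/S_e})$.
\end{proof}

\section{Properties of multi-linear sums}

The integer zeros of the forms of degree less than $e$ are far too sparse for a direct application of Cauchy--Schwarz. They are not pseudorandom either, because of the major arcs. We therefore enlarge them to the solutions of congruences whose moduli have level $T$. This costs a factor $T^{M}$ and gives equidistribution with error $T^{-\eta\Lambda}$. Neither exponent depends on the number of equations, and $T$ may be chosen separately for each frequency.

We prove the next three propositions together, by induction on $e$ with $2\le e\le d$. In the first two, $\bP$ is an $(e-1)$-balanced box of length $m$, and $P=\min P_i$.

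\begin{proposition}[Equidistribution]\label{prop:E}
Suppose that $Q_J$ has level $T$ for $\bP_J$ whenever $2\le|J|<e$. Then, for any vectors $y_J$ and any $N$, the function \eqref{eq:nu} is $(T^{-\eta\Lambda}+P^{-N})$-uniform.
\end{proposition}

\begin{proposition}[Sums over fibres]\label{prop:F}
Let $\phi=\sum_{|J|=e}\alpha_J\cdot F(h_J)$, and let $I\subset[m]$ have size $e$. Then $\cB_{\bP_I}\ll1$ and, for any vectors $y_J$,
\[
\E_\bP\,w\,\psi(\phi)\prod_{2\le|J|<e}V_J\one[F(h_J)=y_J]\ll\cB_{\bP_I}(\alpha_I)^{1/2}.
\]
\end{proposition}

Call a nonnegative function of $(y_J)_{2\le|J|<e}$ \emph{normalized} if its sum over any range $|y_J|\ll|\bP_J|$ is $O(\prod_JV_J)$. Summing over $(y_J)$, we may replace the product in proposition \ref{prop:F} by any normalized function of the values $F(h_J)$. A function of mean one which has period $Q_J\le|\bP_J|$ in each $y_J$ is normalized.

\begin{proposition}[Repulsion]\label{prop:H}
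There are $\sigma=\eta\Lambda S_e$ and $C_e\ll1$ with the following property. Let $\bP$ be $e$-balanced of length $e$. For every chain from $\bP$, multiplication by its modulus is injective on
\[
\{\alpha\in(\R/\Z)^{s_e}:\cB_\bP(\alpha)\ge C_eU_k^{-\sigma}\}.
\]
\end{proposition}

We first record what these statements give in degree $e$.

\begin{corollary}\label{cor:moments}
Let $\bP$ be $e$-balanced of length $e$, and let $Q$ have level $T$ for $\bP$. If $\tau>0$ and $\Lambda$ is large in terms of $d,\tau$, then
\[
\int\cB_\bP(\alpha)^\tau d\alpha\ll|\bP|^{-s_e},\qquad\sum_{0\ne a\in(\Z/Q)^{s_e}}\cB_\bP(a/Q)^\tau\ll T^{-\eta\tau\Lambda}.
\]
\end{corollary}

\begin{proof}
Write $s=s_e$ and assume $\tau\sigma\ge4S_e$. Given a chain, put $\mathcal A_i=\{\cB_\bP\ge C_eU_i^{-\sigma}\}$, so that $\mathcal A_k\subset\dots\subset\mathcal A_0$. Multiplication by $U_0/U_i$ is injective on $\mathcal A_i$. Hence $\mathcal A_i$ has measure at most $(U_i/U_0)^s$.

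For the integral, take a chain with $U_k\ll1$. The set $\mathcal A_k$ and the complement of $\mathcal A_0$ each contribute $O(U_0^{-s})$. The set $\mathcal A_{i-1}\setminus\mathcal A_i$ contributes $O(U_0^{-s}U_i^{2s-\tau\sigma})$, and these terms sum to $O(U_0^{-s})$.

For the sum, we may assume $Q>1$ and take a chain which shows that $Q$ has level $T$. The set $\mathcal A_i$ contains at most $(U_i/U_k)^s\le U_i^s$ of the points $a/Q$. If $\mathcal A_k$ is nonempty, then it contains $0$, so it contains no other such point. There are at most $U_0^s$ points in all. The sum is therefore $\ll\sum_iU_i^{2s-\tau\sigma}\ll U_k^{-\tau\sigma/2}$.
\end{proof}

\subsection{Proof of proposition \ref{prop:E}}

For $e=2$ we have $\nu=1$, and the claim follows from Poisson summation. Let $e>2$, and assume all three propositions in degree $e-1$.

Expand the congruences with $|J|=e-1$ into characters. The trivial character contributes $\int w+O(T^{-\eta\Lambda}+P^{-N})$ by induction. The remaining congruences define a normalized function. So, by proposition \ref{prop:F}, a nontrivial character $(a_J/Q_J)_J$ contributes
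\[
\ll\min_J\cB_{\bP_J}(a_J/Q_J)^{1/2}\ll\prod_{J:\,a_J\ne0}\cB_{\bP_J}(a_J/Q_J)^{\tau},\qquad\tau=2^{-m-1}.
\]
By corollary \ref{cor:moments}, the sum of these terms is $O(T^{-\eta\Lambda})$. \qed

\subsection{Proof of proposition \ref{prop:F}}

Assume proposition \ref{prop:E} in degree $e$. Given $T\ge1$, choose the moduli $Q_J$ by lemma \ref{lem:chain}. Taking $T=1$ in \eqref{eq:compare} shows that $\cB_{\bP_I}\ll1$.

Let $\Xi$ be the sum to be estimated. By \eqref{eq:relax} and lemma \ref{lem:pos},
\[
\Xi\ll T^M\sum_{\gamma'}\E\,\gamma'\,\nu\,\psi(\alpha_I\cdot F(h_I)),
\]
where $\nu$ is as in \eqref{eq:nu}, with $y_J=0$ for every $J$ which meets $I$.

Let $\nu_0$ be the product of the factors of $\nu$ with $J\subset I$. We apply lemma \ref{lem:marginal} with $u=h_I$. Each of its three functions has the form \eqref{eq:nu} in at most $2m$ variables, where a set which meets both copies of $z$ is given modulus $1$. So proposition \ref{prop:E} applies to them. Using the second inequality in \eqref{eq:compare}, and writing $\cB=\cB_{\bP_I}(\alpha_I)$, we obtain
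\[
\Xi\ll T^M(\cB+T^{-\eta\Lambda}+P^{-N}).
\]
Take $T=\max(1,\cB^{-1/(2M)})$. If $\eta\Lambda\ge2M$ and $N$ is large, then \eqref{eq:lower} shows that $\Xi\ll\cB^{1/2}$. \qed

\subsection{Proof of proposition \ref{prop:H}}

Assume propositions \ref{prop:E} and \ref{prop:F} in degree $e$. Let $\bP$ be $e$-balanced of length $e$, and put $P=\min P_i$. The next lemma is the only place where the hypothesis on the ranks enters.

\begin{lemma}\label{lem:modl}
Let $\ell$ be suitable for $\bP$. Each of the following is $O(|\bP|^{-\eta\Lambda S_e})$:
\begin{enumerate}
\item the contribution to $\cB_\bP(0)$ from those $h$ for which $(h_1,\dots,h_{e-1})$ reduces to a point of $\Sigma_e(\F_\ell)$;
\item $\cB_\bP(a/\ell)$, for $a\not\equiv0\bmod\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $T=P^{S_e}$. For $2\le|J|<e$, let $\bP_J'$ be obtained from $\bP_J$ by dividing the side of index $\max J$ by $\ell$. This box is $(e-1)$-balanced, $\ell$ is suitable for $\bP_J$, and $|\bP'_J|\ge P\ge T^{1/S_{|J|}}$. Choose $Q_J'$ for $\bP_J'$ by lemma \ref{lem:chain}. Then $Q_J=\ell Q'_J$ has level $T$ for $\bP_J$, and $V_J/Q_J^{s_{|J|}}\ll T^2$.

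Let $\nu$ be the function \eqref{eq:nu} with these moduli and with all $y_J=0$. Let $\nu_i$ be the product of its factors with $J\subset[i]$. We compare two measures on $(\F_\ell^n)^i$:
\[
\lambda_i(b)=\E_{\bP_{[i]}}\gamma\,\nu_i\,\one[h\equiv b\bmod\ell],\qquad
\lambda_i^0(b)=\ell^{-ni}\prod_{\substack{J\subset[i]\\2\le|J|<e}}\ell^{s_{|J|}}\one[F(b_J)=0].
\]
Let $\Omega_i$ be the set of $b$ with $(b_1,\dots,b_{i-1})\in(Y_i\setminus\Sigma_i)(\F_\ell)$. Put
\[
\Delta_i=\sum_{b\in\Omega_i}|\lambda_i(b)-\lambda_i^0(b)|,\qquad\Delta_0=0.
\]
We claim that $\Delta_i\le\Delta_{i-1}+O(T^{-\eta\Lambda})$.

Fix $h'=(h_1,\dots,h_{i-1})$. The factors of $\nu_i$ with $i\in J$ impose congruences on certain linear forms in $h_i$, say $\rho$ of them. Consider the weighted sum of these factors over $h_i\equiv b_i\bmod\ell$. It vanishes unless all $\rho$ forms vanish at $b_i$ modulo $\ell$. In that case, write $h_i=b_i+\ell v$. The congruences become inhomogeneous linear congruences for $v$ to the moduli $Q'_J$.

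Expand these into characters and apply \eqref{eq:poisson} at scale $P_i/\ell$. The sum becomes $\ell^{\rho-n}$ times a series whose zero term is $1$. Replacing each term of the series by its absolute value gives the series for $b_i=0$, whose value we call $1+E(h')$. Thus $E(h')\geq 0$, and our sum equals
\[
\ell^{\rho-n}(1+\vartheta E(h'))\qquad\text{with }|\vartheta|\le1.
\]
Now $\E\,\gamma\,\nu_{i-1}(1+E)$ is the average of a function \eqref{eq:nu} over the $(e-1)$-balanced box $(P_1,\dots,P_{i-1},P_i/\ell)$. Its moduli are $Q_J$ for $i\notin J$ and $Q_J'$ for $i\in J$, and all have level $T$. Applying proposition \ref{prop:E} to this average and to $\E\,\gamma\,\nu_{i-1}$ gives
\[
\E\,\gamma\,\nu_{i-1}E\ll T^{-\eta\Lambda}.
\]
If $h'$ reduces to a point of $Y_i\setminus\Sigma_i$, then the $\rho$ forms are independent modulo $\ell$, so exactly $\ell^{n-\rho}$ classes $b_i$ occur. For $i\ge2$, this point lies in $\Omega_{i-1}$. Summing over $b_i$ and $h'$ proves the claim.

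Next, for $i\le e$ the hypothesis $t_i\ge\Lambda S_i\ge\Lambda S_e$ gives
\[
|\Sigma_i(\F_\ell)|\ll\ell^{n(i-1)-r_i-\Lambda S_e}.
\]
We have $\lambda_1^0(\Omega_1)=1$, and for $2\le i\le e$,
\[
\lambda_i^0(\Omega_i)=\lambda^0_{i-1}(Y_i\setminus\Sigma_i)\ge\lambda_{i-1}^0(\Omega_{i-1})-O(\ell^{-\Lambda S_e}).
\]
Since $\ell\ge P^\theta$, this and the claim show that $\lambda_e(\Omega_e)\ge1-O(T^{-\eta\Lambda})$. The total mass of $\lambda_e$ is $1+O(T^{-\eta\Lambda})$, by proposition \ref{prop:E}. So its mass outside $\Omega_e$ is $O(T^{-\eta\Lambda})$.

If $(b_1,\dots,b_{e-1})\in Y_e\setminus\Sigma_e$, then the linear form $a\cdot F_e(b_1,\dots,b_{e-1},\cdot)$ is not in the span of the forms which constrain $b_e$. Hence $\psi(a\cdot F_e(b)/\ell)$ has $\lambda_e^0$-integral zero over $\Omega_e$, and
\[
\E\,\gamma\,\nu\,\psi(a\cdot F_e(h)/\ell)\ll T^{-\eta\Lambda}.
\]

Returning from congruences to equations costs a factor $T^M$. This is trivial for (1), and follows from \eqref{eq:compare} for (2). The lemma follows, since $\Lambda$ is large and $P\ge|\bP|^{1/(d2^d)}$.
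\end{proof}

\begin{lemma}\label{lem:three}
For some $\sigma=\eta\Lambda S_e$, the following hold.
\begin{enumerate}
\item If $\bP'$ is a box obtained by dividing one side of $\bP$ by a positive integer $q$, then $\cB_\bP(\alpha)\le\cB_{\bP'}(q\alpha)+O(|\bP|^{-\sigma})$.
\item $\cB_\bP(\alpha)\cB_\bP(\alpha')\ll\cB_\bP(\alpha-\alpha')^{1/2}$.
\item If $\ell$ is suitable, $\ell\alpha=\ell\alpha'$ and $\alpha\ne\alpha'$, then $\cB_\bP(\alpha)\cB_\bP(\alpha')\ll|\bP|^{-2\sigma}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By symmetry, we may assume that the last side is divided. We may also assume that a suitable prime exists, since otherwise $|\bP|\ll1$. Fix $h_1,\dots,h_{e-1}$, and let $L\subset\Z^n$ be the solution group of the $\rho$ linear equations imposed on $h_e$. By lemma \ref{lem:modl}(1), we may discard the terms for which these equations are dependent.

For the other terms, $L$ is a union of $q^{n-\rho}$ cosets of $qL$. So \eqref{eq:coset} gives
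\[
P_e^{\rho-n}\sum_{v\in L}\gamma(v/P_e)\psi(\xi\cdot v)\le(P_e/q)^{\rho-n}\sum_{v\in L}\gamma(qv/P_e)\psi(q\xi\cdot v).
\]
The exponent of $P_e$ in $\prod_JV_J$ is $\rho$. These two expressions are therefore the inner sums in $\cB_\bP(\alpha)$ and $\cB_{\bP'}(q\alpha)$. The terms of $\cB_{\bP'}(q\alpha)$ which we have omitted are nonnegative, so (1) follows.

(2) Write $\cB_\bP(\alpha)\cB_\bP(-\alpha')$ as a sum over pairs of $e$-tuples $h$ and $h+z$. In the $2e$ variables $h_i,z_i$, the phase
\[
\alpha\cdot F_e(h)-\alpha'\cdot F_e(h+z)
\]
has the shape required in proposition \ref{prop:F}. The coefficient of $F_e(h_1,\dots,h_e)$ is $\alpha-\alpha'$.

For each $J\subset[e]$ with $2\le|J|<e$, the sum carries the factor
\[
V_J^2\,\one[F(h_J)=0]\,\one[F((h+z)_J)=0].
\]
The first condition fixes the value $F(h_J)$. The second determines $F(z_J)$ from $F(h_J)$ and the mixed values. So the product of these factors is a normalized function, and proposition \ref{prop:F} applies.

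(3) Combine (2) with lemma \ref{lem:modl}(2).
\end{proof}

We can now prove proposition \ref{prop:H}. Suppose that $\alpha\ne\alpha'$ lie in the set in question and have the same image. Put $\alpha_i=(U_0/U_i)\alpha$, and define $\alpha_i'$ in the same way. Repeated use of lemma \ref{lem:three}(1) gives
\[
\cB_{\bP^{(i)}}(\alpha_i)\ge C_eU_k^{-\sigma}-O\Big(\sum_{j<i}U_j^{-\sigma}\Big)\ge\tfrac12C_eU_k^{-\sigma}
\]
if $C_e$ is large. The same holds for $\alpha_i'$. Take the last $i$ with $\alpha_i\ne\alpha_i'$. Lemma \ref{lem:three}(3) gives $C_e^2U_k^{-2\sigma}\ll U_i^{-2\sigma}\le U_k^{-2\sigma}$, which is false for large $C_e$. This completes the induction. \qed

\section{Weyl's inequality on a variety}

We now pass from multi-linear forms to polynomials. In this section all sides of all boxes equal $P$, and $\cB_P$ denotes the relative bias for such a box.

Given $\bx=(x_1,\dots,x_m)\in(\Z^n)^m$, define a linear map on the homogeneous polynomials of degree $j$ by
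\[
G_j(\bx):\Z[X_1,\dots,X_m]_j\to\Z^{s_j},\qquad X_{a_1}\cdots X_{a_j}\mapsto F_j(x_{a_1},\dots,x_{a_j}).
\]
This construction is compatible with integral linear substitutions among the $x_a$. Let $m_j$ be the number of monomials of degree $j$, and let $2\le e\le d$.

\begin{proposition}\label{prop:EI}
For $2\le j<e$, let $Q_j$ have level $T$ for the box of length $j$. Let $C_j$ be a submodule of $(\Z/Q_j)[X]_j$, and let $y_j:\Z[X]_j\to\Z^{s_j}$ be linear. Then, for any $N$, the function
\begin{equation}\label{eq:nuC}
\prod_{2\le j<e}|C_j|^{s_j}\one[G_j(\bx)\equiv y_j\bmod Q_j\text{ on }C_j]
\end{equation}
is $(T^{-\eta\Lambda}+P^{-N})$-uniform.
\end{proposition}

\begin{proposition}\label{prop:weyl}
Let $\alpha_a\in\R^{s_e}$ be symmetric in $a\in[m]^e$, and let
\[
\phi(\bx)=\frac1{e!}\sum_{a\in[m]^e}\alpha_a\cdot F_e(x_{a_1},\dots,x_{a_e})+\phi_0(\bx),
\]
where $\phi_0$ is any real polynomial of degree less than $e$. Then, for every $a$ and all $y_j$,
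\[
\E\,w\,\psi(\phi)\prod_{2\le j<e}P^{js_jm_j}\one[G_j(\bx)=y_j]\ll\cB_P(\alpha_a)^{2^{-e-2}}.
\]
\end{proposition}

Again we prove the two statements together, by induction on $e$.

\begin{proof}[Proof of proposition \ref{prop:EI}]
The function \eqref{eq:nuC} is an average of functions of the same kind in which each $C_j$ is the whole module. So it suffices to treat that case. For $e=2$ we use Poisson summation.

For $e>2$, expand the congruences of degree $e-1$ into characters. The trivial character is handled by induction. A nontrivial character assigns a frequency $\mu_u\in(Q_{e-1}^{-1}\Z/\Z)^{s_{e-1}}$ to each monomial $X^u$. Apply proposition \ref{prop:weyl} in degree $e-1$, and sum over the values allowed by the remaining congruences. The contribution of the character is then
\[
\ll\min_u\cB_P(u!\,\mu_u)^{2^{-e-1}}\ll\prod_{u:\,\mu_u\ne0}\cB_P(u!\,\mu_u)^\tau,\qquad\tau=2^{-e-1}/m_{e-1},
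\]
where $u!=\prod_au_a!$. The primes dividing $Q_{e-1}$ exceed $d$, so multiplication by $u!$ permutes the nonzero frequencies. Corollary \ref{cor:moments} bounds the total by $O(T^{-\eta\Lambda})$.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:weyl}]
Given $T\ge1$, choose the $Q_j$ by lemma \ref{lem:chain}. By \eqref{eq:relax}, we may replace the equations by congruences at the cost of a factor $T^M$ and a change in $\phi_0$.

For $k\ge0$, introduce $\bh_1,\dots,\bh_k\in(\Z^n)^m$ and corresponding $m$-tuples of indeterminates $H_1,\dots,H_k$. Let $C_j^k\subset(\Z/Q_j)[X,H]_j$ be spanned by the polynomials
\[
p(X+\omega_1H_1+\dots+\omega_kH_k),\qquad p\in\Z[X]_j,\quad\omega\in\{0,1\}^k.
\]
Put $\bar C_j^k=C_j^k\cap(\Z/Q_j)[H]$. Extend $y_j$ to $\Z[X,H]_j$ by first setting $H=0$.

Let $\nu_k(\bx,\bh)$ and $\bar\nu_k(\bh)$ be the functions \eqref{eq:nuC} attached to $C^k$ and $\bar C^k$. Thus $\nu_k$ is supported where all the points $\bx+\omega\cdot\bh$ satisfy the congruences, and it vanishes wherever $\bar\nu_k$ does.

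Put $X'=X+H_{k+1}$. Then $C_j^{k+1}$ is the sum of two copies of $C_j^k$, one in $(X,H)$ and one in $(X',H)$. Their intersection is $\bar C_j^k$. Hence $|C_j^{k+1}|=|C_j^k|^2/|\bar C_j^k|$, and with $\bx'=\bx+\bh_{k+1}$ we have
\begin{equation}\label{eq:double}
\nu_{k+1}=\nu_k(\bx,\bh)\,\nu_k(\bx',\bh)/\bar\nu_k(\bh).
\end{equation}

Define
\[
u_k=\E_{\bx,\bh}\,\nu_k\prod_{\omega\in\{0,1\}^k}w\Big(\frac{\bx+\omega\cdot\bh}{P}\Big)\psi\big((-1)^{|\omega|}\phi(\bx+\omega\cdot\bh)\big).
\]
We must bound $T^M|u_0|$. By proposition \ref{prop:EI}, $\bar\nu_k$ has mass $O(1)$ on the range $|\bh|\ll P$. So Cauchy--Schwarz in $\bh$ and \eqref{eq:double} give $|u_k|^2\ll u_{k+1}$.

The phase in $u_e$ does not depend on $\bx$. It equals
\[
\Phi(\bh)=(-1)^e\sum_{b\in[m]^e}\alpha_b\cdot F_e(h_{1,b_1},\dots,h_{e,b_e}).
\]
By \eqref{eq:double} and proposition \ref{prop:EI}, we may use lemma \ref{lem:marginal} to integrate out $\bx$. This gives
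\[
u_e=\E_\bh\,\bar w\,\bar\nu_e\,\psi(\Phi)+O(T^{-\eta\Lambda}+P^{-N}),
\]
where $\bar w$ is a weight determined by $w$.

It remains to see that $\bar\nu_e$ involves only multi-linear conditions. Each generator of $C_j^e$ is killed by every operator
\[
\frac{\partial}{\partial H_{i,b}}\Big(\frac{\partial}{\partial H_{i,b'}}-\frac{\partial}{\partial X_{b'}}\Big).
\]
Indeed, the first factor kills it if $\omega_i=0$, and the second if $\omega_i=1$. Since $d!$ is invertible modulo $Q_j$, every element of $\bar C_j^e$ has degree at most one in each tuple $H_i$.

Therefore $\bar\nu_e$ is a function of the values $F(h_J)$, where $J$ runs over sets of fewer than $e$ of the $em$ vectors $h_{i,b}$. It has mean one and periods $Q_j\le P^j$, so it is normalized. Write $\cB=\cB_P(\alpha_a)$. By proposition \ref{prop:F},
\[
T^M|u_0|\ll T^M\big(\cB^{1/2}+T^{-\eta\Lambda}+P^{-N}\big)^{2^{-e}}.
\]
Choose $T$ with $T^M=\max(1,\cB^{-2^{-e-2}})$. The result follows from \eqref{eq:lower} when $\Lambda$ and $N$ are large.
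\end{proof}

\section{Proof of theorem \ref{thm:circle}}

We first show that the bias can be large only near rational points of bounded denominator.

\begin{lemma}\label{lem:major}
For every $\epsilon>0$ there is $R$ such that the following holds for all large $P$. If $\alpha\in(\R/\Z)^{s_e}$ and $\cB_P(\alpha)\ge\epsilon$, then $\|q\alpha\|\le RP^{-e}$ for some integer $1\le q\le R$.
\end{lemma}

\begin{proof}
We may assume $\epsilon<1$. Let $R$ be a large integer, and put $\bP'=(P,\dots,P,P/R)$. This box is $e$-balanced when $P$ is large. For $R\le q\le2R$ and large $P$, lemma \ref{lem:three}(1) gives $\cB_{(P,\dots,P,P/q)}(q\alpha)\ge\epsilon/2$.

The functions $\gamma(qv/R)$ have uniformly bounded supports and derivatives. So lemma \ref{lem:pos} gives $\cB_{\bP'}(q\alpha)\gg\epsilon$, with a constant independent of $R$. The gradient of $\cB_{\bP'}$ is $\ll|\bP'|\cB_{\bP'}(0)\ll|\bP'|$. Hence $\cB_{\bP'}\gg\epsilon$ on a ball about $q\alpha$ of radius $\delta\epsilon/|\bP'|$, where $0<\delta<1/2$ is independent of $R$.

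If these balls were disjoint, we would have $\int\cB_{\bP'}\gg R\epsilon^{s_e+1}|\bP'|^{-s_e}$. For large $R$ this contradicts corollary \ref{cor:moments}. So two of the points $q\alpha$ are within $1/|\bP'|=RP^{-e}$ of each other.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:circle}]
Suppose that the system has a nonsingular zero over every $\Q_v$. By homogeneity, we may take the $p$-adic zeros to be integral. The same points are nonsingular zeros of each $\cF_{\le e}$.

We prove by induction on $e$ that $\cF_{\le e}$ satisfies the conclusion of definition \ref{def:HL}. For $e=1$ there are no equations, and we take Lebesgue and Haar measure. Assume the conclusion for $\cF_{<e}$, with measures $\mu_v$ and degree sum $D$. We may assume that $s=s_e\ge1$.

By linearity, it suffices to treat $\chi=\prod_p\chi_p$, where $\chi_p$ is locally constant on $\Z_p^n$ and equals $1$ for almost all $p$. Put
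\[
S(\alpha)=P^{D-n}\sum_{\cF_{<e}(x)=0}w(x/P)\chi(x)\psi(\alpha\cdot f_e(x)).
\]
The normalized count for $\cF_{\le e}$ is $P^{es}\int S(\alpha)\,d\alpha$.

The function $\chi$ is a finite combination of linear phases. So proposition \ref{prop:weyl} with $m=1$ gives $S(\alpha)\ll\cB_P(\alpha)^{2\tau}$, where $\tau=2^{-e-3}$. By corollary \ref{cor:moments},
\begin{equation}\label{eq:L1}
P^{es}\int|S|\ll1,\qquad P^{es}\int_{\cB_P<\epsilon}|S|\ll\epsilon^{\tau}.
\end{equation}
By lemma \ref{lem:major}, for large $R$ and then large $P$, the set $\{\cB_P\ge\epsilon\}$ is contained in the disjoint union of arcs
\[
\big\{a+P^{-e}\beta:\ a\in(\tfrac1{R!}\Z/\Z)^s,\ |\beta|\le R\big\}.
\]

Write $a=\sum_pa_p$ with $a_p\in(\Q_p/\Z_p)^s$. For fixed $a$ and $\beta$, the inductive hypothesis gives
\[
S(a+P^{-e}\beta)\longrightarrow I_\infty(\beta)\prod_pI_p(a_p),
\]
where
\[
I_\infty(\beta)=\int w\,\psi(\beta\cdot f_e)\,d\mu_\infty,\qquad I_p(a_p)=\int\chi_p\,\psi(a_p\cdot f_e)\,d\mu_p.
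\]
Since $S\ll1$, we can pass to the limit on the arcs. The first bound in \eqref{eq:L1} then shows that
\begin{equation}\label{eq:abs}
\int_{\R^s}|I_\infty(\beta)|\,d\beta\cdot\sum_{a\in(\Q/\Z)^s}\prod_p|I_p(a_p)|<\infty.
\end{equation}
The second bound shows that
\begin{equation}\label{eq:limit}
\lim_{P\to\infty}P^{es}\int S(\alpha)\,d\alpha=\int_{\R^s}I_\infty(\beta)\,d\beta\cdot\sum_a\prod_pI_p(a_p).
\end{equation}

It remains to identify the right side. Let $b_p>0$ be the total mass of $\mu_p$. Apply \eqref{eq:abs} with $\chi=1$ and $\int w\,d\mu_\infty>0$. Since $I_\infty$ is continuous and nonzero at $0$, we find that for $\chi=1$,
\begin{equation}\label{eq:euler}
\sum_pb_p^{-1}\sum_{a_p\ne0}|I_p(a_p)|<\infty.
\end{equation}
Changing one factor of the test function at a time in \eqref{eq:abs} shows that $I_\infty$ is integrable for every $w$, and that $I_p$ is summable for every $\chi_p$. We may therefore define
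\begin{align*}
\mu'_\infty(w)&=\int I_\infty(\beta)\,d\beta=\lim_{t\to\infty}t^s\int w\exp(-\pi t^2|f_e|^2)\,d\mu_\infty,\\
\mu_p'(\chi_p)&=\sum_{a_p}I_p(a_p)=\lim_{k\to\infty}p^{ks}\int_{f_e\equiv0\bmod p^k}\chi_p\,d\mu_p.
\end{align*}

The limit formulas show that these functionals are positive. So they are Radon measures, and they are supported on the zeros of $\cF_{\le e}$. Near a nonsingular zero, the forms of $\cF_{\le e}$ are part of a system of local coordinates, and the same formulas show that $\mu_v'$ is the Leray measure there.

In particular, the total mass $b'_p$ of $\mu_p'$ is positive. By \eqref{eq:euler}, $\sum_p|b_p'/b_p-1|<\infty$, so $\prod_pb_p'$ converges absolutely to a positive number. Finally, the right side of \eqref{eq:limit} equals $\mu'_\infty(w)\prod_p\mu_p'(\chi_p)$. This completes the induction.

We have used only values of $m$ and $\tau^{-1}$ which are bounded in terms of $d$. So one value $\Lambda=C(d)$ suffices throughout.
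\end{proof}

\begin{thebibliography}{99}

\bibitem{AH} T. Ananyan and M. Hochster, \emph{Small subalgebras of polynomial rings and Stillman's conjecture}, J. Amer. Math. Soc. 33 (2020).

\bibitem{Birch-odd} B. J. Birch, \emph{Homogeneous forms of odd degree in a large number of variables}, Mathematika 4 (1957), 102--105.

\bibitem{Birch} B. J. Birch, \emph{Forms in many variables}, Proc. Roy. Soc. London Ser. A 265 (1961/62), 245--263.

\bibitem{BR} M. Borovoi and Z. Rudnick, \emph{Hardy--Littlewood varieties and semisimple groups}, Invent. Math. 119 (1995).

\bibitem{BHB} T. Browning and R. Heath-Brown, \emph{Forms in many variables and differing degrees}, J. Eur. Math. Soc. 19 (2017), 357--394.

\bibitem{CM} B. Cook and \'A. Magyar, \emph{Diophantine equations in the primes}, Invent. Math. 198 (2014).

\bibitem{Dav} H. Davenport, \emph{Cubic forms in thirty-two variables}, Philos. Trans. Roy. Soc. London Ser. A 251 (1959), 193--232.

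\bibitem{DW} R. Dietmann and T. D. Wooley, \emph{Systems of cubic forms: semistability, minimal models and local solubility}, arXiv:2612.43720.

\bibitem{FM} C. Frei and M. Madritsch, \emph{Forms of differing degrees over number fields}, Mathematika 63 (2017), 92--123.

\bibitem{GT} B. Green and T. Tao, \emph{The primes contain arbitrarily long arithmetic progressions}, Ann. of Math. 167 (2008).

\bibitem{Lampert} A. Lampert, \emph{Small ideals in polynomial rings and applications}, arXiv:2309.16847.

\bibitem{LSZ} A. Lampert, A. Snowden and T. Ziegler, \emph{Polynomial bounds for Birch's theorem}, arXiv:2512.00697.

\bibitem{LZ} A. Lampert and T. Ziegler, \emph{Relative rank and regularization}, Forum Math. Sigma 12 (2024), e29.

\bibitem{Lovett} S. Lovett, \emph{The analytic rank of tensors and its applications}, Discrete Analysis (2019).

\bibitem{RM1} S. L. Rydin Myerson, \emph{Quadratic forms and systems of forms in many variables}, Invent. Math. 213 (2018).

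\bibitem{RM2} S. L. Rydin Myerson, \emph{Systems of cubic forms in many variables}, J. Reine Angew. Math. 757 (2019).

\bibitem{Schmidt} W. M. Schmidt, \emph{The density of integer points on homogeneous varieties}, Acta Math. 154 (1985), 243--296.

\bibitem{Yeon} K. Yeon, \emph{On two forms in many variables of different degrees}, arXiv:2609.17864.

\end{thebibliography}

\end{document}
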